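# Lyubeznik's conjecture on associated primes holds for all locally unramified regular rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be any regular ring. We prove that a local cohomology module $H^i_I(R)$ has only finitely many associated primes $Q$ for which $R_Q$ is unramified. In particular, Lyubeznik's conjecture holds for every regular $\mathbb Q$-algebra, and for every regular ring $R$ such that $R/pR$ is regular for all primes $p$. This removes the hypotheses of excellence, finite Krull dimension and $F$-finiteness from a theorem of Murayama. The result holds for all Lyubeznik functors and also allows some ramification. By an example of Ma, it cannot hold for arbitrary ramification.

## 1. Introduction

Regular rings are Noetherian. They are not assumed to be excellent or of finite Krull dimension. A regular local ring $(O,\mathfrak m)$ is *unramified* if it contains a field, or if it has mixed characteristic $(0,p)$ and $p\notin\mathfrak m^2$.

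A *Lyubeznik functor* on $R$ is a finite composition of functors of two kinds:

- $H^i_Y(-)$, for $Y\subseteq\operatorname{Spec}R$ locally closed;
- the kernel of an arrow in the long exact sequence
$$\cdots\to H^i_{Y'}(-)\to H^i_Y(-)\to H^i_{Y\setminus Y'}(-)\to\cdots,$$
for $Y'$ closed in $Y$.

Huneke [Hun], for local rings, and Lyubeznik [L93], in general, conjectured that $\operatorname{Ass}H^i_I(R)$ is finite when $R$ is regular. Lyubeznik made the same conjecture for $T(R)$, where $T$ is any Lyubeznik functor.

### Previously known results

Finiteness of $\operatorname{Ass}T(R)$ was known for the following regular rings:

- rings of characteristic $p$ [HS, L97];
- local or affine algebras over a field of characteristic zero [L93], and differentiably admissible ones [NB];
- unramified local rings [L00].

For $T=H^i_I$ it was known for smooth algebras over Dedekind domains [BBLSZ, CS]. For iterated local cohomology with closed supports it was known for $\mathbb Z[x_1,\dots,x_n]$ [HNPW].

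The strongest general results are due to Murayama [Mur]. He assumes that $R$ is **excellent and of finite Krull dimension**. His Theorem B treats all $T$ when $R\supseteq\mathbb Q$. His Theorem A treats $T=H^i_I$ when each $R/pR$ is regular and **$F$-finite**, and has a variant over a Dedekind base, discussed below.

In the other direction, Ma [Ma] constructed ramified regular local rings with $\operatorname{Ass}H^i_I(R)$ infinite. So some restriction on ramification is necessary.

### New results

We show that no other restriction is needed.

**Definition.** A prime $\mathfrak m$ of a regular ring $R$ is *mild* if $R_{\mathfrak m}$ contains a field, or if $R_{\mathfrak m}$ has mixed characteristic $(0,p)$ and satisfies both of the following.

- **(M1)** $p=u\pi^e$ in $R_{\mathfrak m}$, where $u$ is a unit and $\pi$ is part of a regular system of parameters.
- **(M2)** There is a flat local map $R_{\mathfrak m}\to V[[x_1,\dots,x_n]]$, where $V$ is a complete discrete valuation ring (DVR) with algebraically closed residue field.

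Condition (M2) follows from (M1) when $p\nmid e$ (Lemma 6.1). In particular, $\mathfrak m$ is mild whenever $R_{\mathfrak m}$ is unramified.

**Theorem A.** *Let $R$ be any regular ring and $T$ a Lyubeznik functor on $R$. Only finitely many associated primes of $T(R)$ are contained in a mild prime. In particular, $R_Q$ is ramified for all but finitely many $Q\in\operatorname{Ass}T(R)$.*

**Corollary B.** *Let $R$ be regular. In each of the following cases, $\operatorname{Ass}T(R)$ is finite for every Lyubeznik functor $T$.*

1. *$R$ contains $\mathbb Q$.*
2. *$R/pR$ is regular or zero for every prime number $p$.*
3. *$R$ is flat over a Dedekind domain $A$, and the following holds for every prime $\mathfrak p$ with $A_{\mathfrak p}$ of mixed characteristic $(0,p)$: the ring $R/\mathfrak pR$ is regular or zero, and either $A/\mathfrak p$ is perfect or $p$ does not divide the absolute ramification index of $A_{\mathfrak p}$.*
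4. *$R$ is a localization of a smooth algebra over a Dedekind domain.*

Case (1), together with [HS, L97], settles both conjectures for all regular rings containing a field. Case (2) removes excellence, finite dimension and $F$-finiteness from Murayama's theorem, and extends it to all Lyubeznik functors. For example, it covers every smooth algebra over an arbitrary unramified regular local ring.

In characteristic zero we prove a stronger statement.

**Theorem C.** *Let $S$ be a smooth $\mathbb Q$-algebra, $M$ a holonomic $D_S$-module, and $S\to R$ any homomorphism to a regular ring. Then $R\otimes_SM$ has finitely many associated primes. Its Bass numbers are bounded by a constant independent of the prime and the degree.*

**Scope over a Dedekind base.** Murayama states his Theorem A for $R$ flat with regular fibres over an arbitrary Dedekind domain $A$. In that setting, Lemma 6.1 shows that a prime is mild unless $p$ divides the ramification index of $A$ and the residue field extension is inseparable. His proof writes the completed local rings of $R$ as power series rings over DVRs. Wherever such a presentation exists, the prime is mild by Lemma 6.1(a). I make no claim about primes that are not mild.

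### Method

Section 2 embeds $T(R)$ in a cokernel, whose formation commutes with base change. Section 3 writes a regular $\mathbb Q$-algebra $R$ as a direct limit of smooth algebras. Its main result is that a holonomic module becomes Tor-independent from $R$, near any given prime, at a finite stage. Section 4 shows that $D$-submodules of localizations in characteristic $p$ are generated by elements with simple poles. Section 5 uses this as a chain condition, in place of finite length.

The idea of applying Néron–Popescu desingularization to this problem is Murayama's, but no result of [Mur] is used. Lifting differential operators, and using a finitely generated module to exclude almost all $p$, are ideas from [BBLSZ]. Theorem 4.2 is modelled on [ABL] and on Lyubeznik's theory of roots [L97].

## 2. Reduction to a cokernel

**Proposition 2.1.** *Let $R$ be a Noetherian domain and $T$ a Lyubeznik functor. There are nonzero $g_1,\dots,g_m\in R$, with product $f$, and an integer matrix $\gamma$ such that $T(R)$ embeds in*
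$$C=\operatorname{coker}\Big(\gamma\colon\bigoplus_{i=1}^mR_{g_i}\to (R_f)^s\Big).$$

*Proof.* Let $K=\operatorname{Frac}R$. Call a submodule of $K^r$ *standard* if it has the form $\alpha(G\cap\ker\beta)$, where $G=\bigoplus R_{g_i}\subseteq K^m$ with all $g_i\ne0$, and $\alpha,\beta$ are integer matrices.

The submodules $0$ and $R$ of $K$ are standard. Standard submodules are closed under finite direct sums and images under integer matrices, hence under finite sums. They are also closed under localization at a nonzero element.

If $N=\alpha(G\cap\ker\beta)$ and $N'=\alpha'(G'\cap\ker\beta')$ are standard and $\delta$ is an integer matrix, then $N\cap\delta^{-1}N'$ is standard. Indeed, it is the image under $(z,z')\mapsto\alpha z$ of
$$\{(z,z')\in G\oplus G' : \beta z=0,\ \beta'z'=0,\ \delta\alpha z=\alpha'z'\}.$$

Call $N'/N$ a *standard subquotient* if $N\subseteq N'$ are standard. Suppose that a map $N_1'/N_1\to N_2'/N_2$ of standard subquotients is induced by an integer matrix $\delta$. Its kernel is $(N_1'\cap\delta^{-1}N_2)/N_1$ and its image is $(\delta N_1'+N_2)/N_2$. Both are standard subquotients. So is the cohomology of a complex of such maps.

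For a finite list $a$ of nonzero elements of $R$, put $\mathcal C(a)=\bigotimes_j[R\to R_{a_j}]$. Let $\mathcal C^+(a)$ be the Čech complex of the open sets $D(a_j)$. If $Y=V(a)\cap\bigcup_jD(b_j)$, then $H^*_Y(M)$ is the cohomology of $\mathcal C(a)\otimes \mathcal C^+(b)\otimes M$. If $Y'=Y\cap V(a')$, the maps
$$H^i_{Y'}(M)\to H^i_Y(M)\to H^i_{Y\setminus Y'}(M)$$
are obtained by tensoring this complex with $\mathcal C(a')\to R\to \mathcal C^+(a')$. The kernel of the connecting map is the image of the second map.

When $M$ is a standard subquotient, all terms of these complexes are standard subquotients, and all maps are induced by integer matrices. By induction on the number of factors of $T$, we get $T(R)\cong N'/N$ with $N\subseteq N'\subseteq K^r$ standard.

Write $N=\alpha(G\cap\ker\beta)$, and choose $g\neq0$ with $N'\subseteq (R_g)^r$. Add to $G$ a summand $R_g$ on which $\alpha$ and $\beta$ vanish. Then $N'\subseteq(R_f)^r$. For $\gamma=(\alpha,\beta)$, the map $N'\to C$ given by $v\mapsto(v,0)$ has kernel $N$. ∎

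## 3. Characteristic zero

### 3.1. Standard facts

For a smooth $\mathbb Q$-algebra $S$, let $D_S$ be its ring of differential operators. We use the following facts [HTT, §§3.1–3.2]. They are stated there over $\mathbb C$, and follow over $\mathbb Q$ by faithfully flat descent.

- **(H1)** $S$ is holonomic. Holonomic modules are closed under finite direct sums, submodules, quotients and $M\mapsto M[1/g]$.
- **(H2)** If $S\to S'$ is any map of smooth $\mathbb Q$-algebras and $M$ is holonomic, then each $\operatorname{Tor}^S_j(M,S')$ is naturally a holonomic $D_{S'}$-module.
- **(H3)** If $S$ is a domain and $M$ is holonomic, then $M[1/g]$ is finite free over $S[1/g]$ for some $g\ne0$.

We also use two facts about constructible sets. First, a constructible subset of a Noetherian spectrum contains the generic points of its closure. It therefore has finitely many minimal elements. The second fact is from [EGA IV, §8.3].

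- **(L)** Let $A=\varinjlim A_\mu$, and let $E,F\subseteq\operatorname{Spec}A_{\mu_0}$ be constructible. If the preimage of $E$ in $\operatorname{Spec}A$ lies in that of $F$, then the same holds in $\operatorname{Spec}A_\mu$ for all large $\mu$.

For an $S$-module $M$, put
$$W_j(M)=\{\mathfrak s\in\operatorname{Spec}S:\operatorname{Tor}_j^S(M,\kappa(\mathfrak s))\ne0\}.$$
This set is empty for $j>\dim S$.

**Lemma 3.1.** *If $M$ is holonomic, the function $\mathfrak s\mapsto\dim_{\kappa(\mathfrak s)}\operatorname{Tor}^S_j(M,\kappa(\mathfrak s))$ is bounded and has constructible level sets. In particular, $W_j(M)$ is constructible.*

*Proof.* Fix $\mathfrak s$. By generic smoothness, (H2) and (H3), there is $g\notin\mathfrak s$ such that $S'=(S/\mathfrak s)[1/g]$ is smooth and all $\operatorname{Tor}^S_j(M,S')$ are finite free over $S'$. For $\mathfrak s'\in\operatorname{Spec}S'$ we then have
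$$\operatorname{Tor}^S_j(M,\kappa(\mathfrak s'))=\operatorname{Tor}^S_j(M,S')\otimes_{S'}\kappa(\mathfrak s').$$
So the function is finite and constant on a dense open subset of $V(\mathfrak s)$. Conclude by Noetherian induction. ∎

The next lemma is a form of the classical acyclicity criterion.

**Lemma 3.2.** *Let $M$ be an $S$-module and $S\to B$ a map to a regular ring. The following are equivalent.*

1. *$\operatorname{Tor}_j^S(M,B)=0$ for all $j>0$.*
2. *For every $j$, each prime of $B$ lying over a point of $W_j(M)$ has height at least $j$.*

*Proof.* For $Q\in\operatorname{Spec}B$ of height $h$, consider the spectral sequence
$$E^2_{a,b}=\operatorname{Tor}_a^{B_Q}\big(\operatorname{Tor}^S_b(M,B)_Q,\kappa(Q)\big)\Rightarrow\operatorname{Tor}^S_{a+b}(M,\kappa(Q)).$$
Its terms vanish for $a>h$. So (1) implies (2).

If (1) fails, let $b>0$ be maximal with $\operatorname{Tor}^S_b(M,B)\neq0$, and let $Q$ be an associated prime of this module. By the Koszul resolution of $\kappa(Q)$, the term $E^2_{h,b}$ is the socle of $\operatorname{Tor}^S_b(M,B)_Q$, which is nonzero. This corner term survives. Thus $Q$ has height $h$ and lies over $W_{h+b}(M)$, so (2) fails. ∎

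### 3.2. Tor-independence at a finite stage

Let $R$ be a regular $\mathbb Q$-algebra. By Néron–Popescu desingularization [Pop, Swa], $R=\varinjlim S_\lambda$ for a directed system of smooth $\mathbb Q$-algebras.

For a holonomic module $M$ over $S_\lambda$ and $\mu\ge\lambda$, put $M_\mu=S_\mu\otimes_{S_\lambda}M$. It is holonomic by (H2). Say that $M$ is *transverse at* $P\in\operatorname{Spec}R$ if
$$\operatorname{Tor}_j^{S_\lambda}(M,R_P)=0\quad\text{for all }j>0.$$

When $P$ is fixed, $O_\mu$ denotes the localization of $S_\mu$ at the preimage of $P$. Then $R_P=\varinjlim O_\mu$, and all these maps are local. Given finitely many elements of $R$ or $R_P$, we fix lifts to some stage and use the same letters for their images at later stages.

A regular system of parameters of $R_P$ lifts to part of a regular system of parameters of $O_\mu$. This is because a linear relation in the cotangent space of $O_\mu$ would give one in the cotangent space of $R_P$.

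**Lemma 3.3.** *Let $M$ be holonomic over $S_\lambda$.*

*(a) The set of primes of $R$ at which $M$ is transverse is open.*

*(b) Fix $P\in\operatorname{Spec}R$ and $g\in R$. Suppose that $\operatorname{Tor}^{S_\lambda}_{>0}(M,R_P[1/g])=0$. Then for all large $\mu$,*
$$\operatorname{Tor}^{S_\lambda}_{>0}(M,O_\mu[1/g])=0\quad\text{and}\quad\operatorname{Tor}^{S_\mu}_{>0}(M_\mu,R_P[1/g])=0.$$

*Proof.* (a) Let $E_j$ be the preimage of $W_j(M)$ in $\operatorname{Spec}R$. By Lemma 3.2, $M$ fails to be transverse at $P$ exactly when, for some $j$, the prime $P$ contains a minimal element of $E_j$ of height less than $j$. By Lemma 3.1 there are only finitely many such minimal elements.

(b) Let $d=\operatorname{ht}P$ and fix $j$ with $1\le j\le\dim S_\lambda$. Let $E\subseteq\operatorname{Spec}R_P$ and $E_\mu\subseteq\operatorname{Spec}O_\mu$ be the sets of primes that lie over $W_j(M)$ and do not contain $g$. These sets are constructible. By Lemma 3.2, all primes in $E$ have height at least $j$. We claim that the same holds for $E_\mu$ when $\mu$ is large.

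If $E$ is empty, then $E_\mu$ is empty for large $\mu$, by (L).

Otherwise $j\le d$, and the closure of $E$ is defined by a proper ideal of height at least $j$. Choose a system of parameters $y_1,\dots,y_d$ of $R_P$ with $E\subseteq V(y_1,\dots,y_j)$. Choose also a regular system of parameters $x_1,\dots,x_d$ of $R_P$. For large $\mu$:

- $E_\mu\subseteq V(y_1,\dots,y_j)$, by (L);
- a power of each $x_i$ lies in $(y_1,\dots,y_d)O_\mu$.

Since $(x_1,\dots,x_d)O_\mu$ has height $d$, so does the proper ideal $(y_1,\dots,y_d)O_\mu$. Hence $y_1,\dots,y_d$ is a regular sequence in $O_\mu$, and every prime containing $y_1,\dots,y_j$ has height at least $j$. This proves the claim.

Lemma 3.2 now gives the first vanishing. By change of rings, that vanishing gives
$$\operatorname{Tor}^{S_\mu}_j(M_\mu,R_P[1/g])=\operatorname{Tor}^{S_\lambda}_j(M,R_P[1/g]),$$
and the second vanishing follows. ∎

**Theorem 3.4.** *Let $M$ be holonomic over $S_\lambda$ and let $P\in\operatorname{Spec}R$. Then $M_\mu$ is transverse at $P$ for all large $\mu$.*

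*Proof.* Call $M$ *good at $P$* if the conclusion holds. We use induction on $d=\operatorname{ht}P$, treating all $\lambda$ and $M$ at once. We may always replace $M$ by some $M_\mu$.

Choose $x_1,\dots,x_d\in P$ forming a regular system of parameters of $R_P$. We may assume that they lift to $S_\lambda$. Write $(x)=(x_1,\dots,x_d)$.

**Step 1. For every holonomic $M$ and every $i$, the module $M[1/x_i]$ is good at $P$.**

Let $Q\subsetneq P$. By induction and Lemma 3.3(a), some $M_\mu$ is transverse on a neighbourhood $D(g)$ of $Q$. By Lemma 3.3(b), for all large $\nu$ the module $M_\nu$ is transverse at every point of $D(g)\cap\operatorname{Spec}R_P$.

Finitely many such sets $D(g)$ cover the punctured spectrum of $R_P$. Thus, for large $\nu$, the module $M_\nu$ is transverse at every $Q\subsetneq P$. Therefore
$$\operatorname{Tor}_{>0}^{S_\nu}(M_\nu[1/x_i],R_P)=\operatorname{Tor}_{>0}^{S_\nu}(M_\nu,R_P[1/x_i])=0.$$

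**Step 2. Every $(x)$-power-torsion holonomic module $M$ is good at $P$.**

Put $\bar O_\mu=O_\mu/(x)$. We first recall Kashiwara's lemma: for every $(x)$-power-torsion $D_{S_\mu}$-module $N$,
$$\operatorname{Tor}_a^{S_\mu}(N,\bar O_\mu)=0\quad\text{for }a\ne d.\tag{1}$$

To see this, replace $N$ by $N\otimes O_\mu$. The Tor modules are then the Koszul homology of $x_1,\dots,x_d$ on $N$. Since we are in characteristic zero, there are derivations $\partial_i$ of $O_\mu$ with $\partial_i(x_j)=\delta_{ij}$. If $x_1^nz=0$ with $n\geq1$, then $x_1^{n-1}(nz+x_1\partial_1z)=0$. Induction on $n$ gives $z\in x_1N$. So $x_1$ is surjective on $N$. Its kernel is stable under $\partial_2,\dots,\partial_d$, and repeating the argument proves (1).

Put $L_\mu=\operatorname{Tor}_d^{S_\mu}(M_\mu,\bar O_\mu)$. By (1) and change of rings, every $\bar O_\mu$-module $E$ satisfies
$$\operatorname{Tor}_j^{S_\mu}(M_\mu,E)\cong\operatorname{Tor}_{j-d}^{\bar O_\mu}(L_\mu,E).\tag{2}$$

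By (H2) and (1), the spectral sequence
$$\operatorname{Tor}_a^{S_\mu}\big(\operatorname{Tor}_b^{S_\lambda}(M,S_\mu),\bar O_\mu\big)\Rightarrow\operatorname{Tor}^{S_\lambda}_{a+b}(M,\bar O_\mu)$$
is concentrated in the column $a=d$. Combining this with (2) at stage $\lambda$ gives isomorphisms of $\bar O_\mu$-modules
$$L_\mu\cong\operatorname{Tor}_d^{S_\lambda}(M,\bar O_\mu)\cong L_\lambda\otimes_{\bar O_\lambda}\bar O_\mu.$$

Now $\varinjlim\bar O_\mu=\kappa(P)$. The maximal ideal of $\bar O_\lambda$ is finitely generated and maps to zero in $\kappa(P)$. So it maps to zero in $\bar O_\mu$ for large $\mu$. For such $\mu$, the map $\bar O_\lambda\to\bar O_\mu$ factors through a field, and hence $L_\mu$ is free.

By (2), $\operatorname{Tor}_j^{S_\mu}(M_\mu,\kappa(P))=0$ for $j\neq d$. For $Q\subsetneq P$, all $\operatorname{Tor}_j^{S_\mu}(M_\mu,\kappa(Q))$ vanish, because some $x_i$ is invertible in $\kappa(Q)$. Lemma 3.2 with $B=R_P$ shows that $M_\mu$ is transverse at $P$.

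**Step 3. For $0\le i\le d$, every $(x_1,\dots,x_i)$-power-torsion holonomic module is good at $P$.**

The case $i=d$ is Step 2, and the case $i=0$ is the theorem. We pass from $i$ to $i-1$.

Let $M$ be $(x_1,\dots,x_{i-1})$-power-torsion. Factor the map $M\to M[1/x_i]$ through its image $N$:
$$0\to M'\to M\to N\to0,\qquad 0\to N\to M[1/x_i]\to M''\to0.$$
All these modules are holonomic, and $M'$ and $M''$ are $(x_1,\dots,x_i)$-power-torsion.

The modules $M[1/x_i]$ and $M''$ are good at $P$, and their formation commutes with base change. Replace $M$ by a suitable $M_\mu$ and form the two sequences anew. We may then assume that $M[1/x_i]$ and $M''$ are transverse at $P$. The second sequence shows that $N$ is transverse at $P$.

Apply Lemma 3.3(b) to $N$ with $g=1$. For large $\mu$, the module $N_\mu$ is transverse at $P$, and the sequence
$$0\to O_\mu\otimes M'\to O_\mu\otimes M\to O_\mu\otimes N\to0$$
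is exact. Since $M'$ is good at $P$, the module $M'_\mu$ is also transverse at $P$ for large $\mu$. Hence so is $M_\mu$. ∎

### 3.3. Proof of Theorem C

The map $S\to R$ factors through some $S_\lambda$. By (H2) we may assume $S=S_\lambda$. Put $C=R\otimes_SM$.

By Theorem 3.4 and Lemma 3.3(a), $\operatorname{Spec}R$ is covered by finitely many open sets $U$, on each of which some $M_\mu$ is transverse. Fix such a pair $U,\mu$. For $Q\in U$ of height $h$, self-duality of the Koszul complex and transversality give
$$\operatorname{Ext}^i_{R_Q}(\kappa(Q),C_Q)\cong\operatorname{Tor}^{R_Q}_{h-i}(C_Q,\kappa(Q))\cong\operatorname{Tor}^{S_\mu}_{h-i}(M_\mu,\kappa(Q)).$$
Lemma 3.1 therefore bounds the Bass numbers.

Let $E_j$ be the preimage of $W_j(M_\mu)$ in $\operatorname{Spec}R$. Suppose that $Q\in U\cap\operatorname{Ass}C$. Taking $i=0$ shows that $Q\in E_h$. By Lemma 3.2 applied to $R_Q$, every element of $E_h$ contained in $Q$ has height at least $h$. So $Q$ is a minimal element of $E_h$.

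Only finitely many of the sets $E_j$ are nonempty, and each has finitely many minimal elements. Hence $U\cap\operatorname{Ass}C$ is finite. ∎

## 4. Submodules of localizations in characteristic $p$

Let $k$ be an algebraically closed field of characteristic $p$, and let $B=k[[x_1,\dots,x_n]]$. The letter $q$ denotes a power of $p$. Write $F_q^*$ for base change along the map $b\mapsto b^q$, which is faithfully flat.

The ring of $k$-linear differential operators on $B$ is
$$D=\bigoplus_\alpha B\,\partial^{[\alpha]}=\bigcup_q\operatorname{End}_{B^q}(B).$$
Here the $\partial^{[\alpha]}$ are defined by $z(x+t)=\sum_\alpha\partial^{[\alpha]}(z)\,t^\alpha$. The same formula defines their action on each localization $B_g$.

Fix nonzero $g_1,\dots,g_m\in B$, and put
$$G=\bigoplus_iB_{g_i},\qquad G_0=\bigoplus_iB\,g_i^{-1}\subseteq G.$$
We use two published results.

- **(Lyubeznik)** $G$ has finite length as a $D$-module, and each composition factor is a direct summand of an $F$-finite $F$-module [L97, Theorems 3.2, 5.6, 5.7]. Hence each composition factor has finite Bass numbers [L97, Theorem 2.11].
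- **(Gabber)** Consider a $k$-linear abelian category whose objects have finite length and whose Hom spaces are finite-dimensional. If every object is a subquotient of a finite power of one fixed object, then the category has a projective generator [Del, Proposition 2.14].

**Lemma 4.1.** *If $L$ is a composition factor of $G$, then $\operatorname{End}_D(L)=k$.*

*Proof.* Let $\varphi\in\operatorname{End}_D(L)$. Choose $P\in\operatorname{Ass}_BL$ and put $\kappa=\kappa(P)$. The socle $\Sigma$ of $L_P$ is a nonzero finite-dimensional $\kappa$-vector space, and $\varphi$ acts on it.

Fix $q$. By the Morita equivalence between $B^q$ and $\operatorname{End}_{B^q}(B)$, we can write $L=F_q^*L'$ and $\varphi=F_q^*\varphi'$, where $\varphi'$ is an endomorphism of a $B$-module $L'$. Let $(z_i)$ be a basis of the socle of $L'_P$, and write $\varphi'z_i=\sum_j a_{ji}z_j$ with $a_{ji}\in B_P$.

By flatness, $(0:_{L_P}P^{[q]})$ is free over $B_P/P^{[q]}B_P$ with basis $(1\otimes z_i)$. In this basis $\varphi$ has matrix $(a_{ji}^q)$. The ring $B_P/P^{[q]}B_P$ has one-dimensional socle, say generated by $\sigma$. So $(\sigma\otimes z_i)$ is a basis of $\Sigma$ in which $\varphi$ has entries in $\kappa^q$.

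The characteristic polynomial of $\varphi|_\Sigma$ therefore has coefficients in $\kappa_\infty=\bigcap_q\kappa^q$.

We claim that $\kappa_\infty=k$. The normalization $\tilde B$ of $B/P$ is a Noetherian normal local domain with residue field $k$. A nonzero element of $\kappa_\infty$ has value zero under every discrete valuation of $\kappa$, so it is a unit of $\tilde B$. Thus $\kappa_\infty$ is a subfield of $\tilde B$ containing $k$, and it embeds over $k$ in the residue field. This proves the claim.

So $\varphi|_\Sigma$ has an eigenvalue $c\in k$. The $D$-linear map $\varphi-c$ is not injective, and $L$ is simple. Hence $\varphi=c$. ∎

**Theorem 4.2.** *Every $D$-submodule $N\subseteq G$ is generated over $D$ by $N\cap G_0$.*

*Proof.* Consider the category of $D$-module subquotients of finite powers of $G$. By Lemma 4.1 and induction on length, its Hom spaces are finite-dimensional. Let $\Pi$ be a projective generator, and let $w_1,\dots,w_r$ generate $\Pi$ over $D$.

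The elements $\psi(w_j)$, for $\psi\in\operatorname{Hom}_D(\Pi,G)$, span a finite-dimensional $k$-subspace of $G$. Choose $q$ so that this subspace lies in $\bigoplus_i Bg_i^{-q}$. Every $D$-submodule of $G$ is a sum of images of $\Pi$. Consequently:
$$\text{every $D$-submodule of $G$ is generated by its intersection with }\textstyle\bigoplus_iBg_i^{-q}.\tag{3}$$

It remains to lower the exponent from $q$ to $1$. For a $B$-submodule $E\subseteq G$, let $E^{[q]}$ be the $B$-span of the componentwise $q$-th powers of its elements. The isomorphism $F_q^*G\to G$ given by $b\otimes z\mapsto bz^q$ identifies $F_q^*E$ with $E^{[q]}$. By faithful flatness, the operation $E\mapsto E^{[q]}$ is injective and commutes with finite intersections. Also $G_0^{[q]}=\bigoplus_i Bg_i^{-q}$.

If $E$ is a $D$-submodule, then so is $E^{[q]}$. This follows from the Leibniz rule, because $\partial^{[\alpha]}(z^q)$ equals $(\partial^{[\alpha/q]}z)^q$ when $q$ divides $\alpha$, and is zero otherwise.

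Put $N_0=D\cdot(N\cap G_0)\subseteq N$. By (3), the $D$-module $N^{[q]}$ is generated by
$$N^{[q]}\cap G_0^{[q]}=(N\cap G_0)^{[q]}\subseteq N_0^{[q]}.$$
Hence $N^{[q]}=N_0^{[q]}$, and so $N=N_0$. ∎

## 5. Proof of Theorem A

A regular ring is a finite product of domains, so we may assume that $R$ is a domain. If $R$ has positive characteristic, then $\operatorname{Ass}T(R)$ is finite by [L97, Corollary 2.14]. Assume from now on that $R$ has characteristic zero.

Let $X$ be the set of primes of $R$ contained in a mild prime. By Proposition 2.1, it suffices to show that $X\cap\operatorname{Ass}C$ is finite, where
$$C=\operatorname{coker}(\gamma\colon G\to H),\qquad G=\bigoplus_{i=1}^mR_{g_i},\qquad H=(R_f)^s.$$

### Step 1. Primes containing no prime number

Map $S=\mathbb Q[t_1,\dots,t_m]$ to $R\otimes\mathbb Q$ by $t_i\mapsto g_i$. By (H1), the module
$$M=\operatorname{coker}\Big(\gamma\colon\bigoplus_iS_{t_i}\to (S_{t_1\cdots t_m})^s\Big)$$
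is holonomic. We have $C\otimes\mathbb Q=(R\otimes\mathbb Q)\otimes_SM$. By Theorem C, only finitely many associated primes of $C$ contain no prime number.

Every other associated prime contains a minimal prime $\mathfrak p$ of $pR$, for some prime number $p$. We will show that the set
$$X_{\mathfrak p}=X\cap V(\mathfrak p)\cap\operatorname{Ass}C$$
is finite for every such $\mathfrak p$, and empty for all but finitely many.

Fix $\mathfrak p$ and put $\bar R=R/\mathfrak p$. The ideal $\mathfrak p$ has height one, so it is locally principal. Thus, for any $R$-module $E$, the module $\operatorname{Tor}_1^R(E,\bar R)$ is locally isomorphic to $(0:_E\mathfrak p)$. Therefore
$$\operatorname{Ass}\operatorname{Tor}_1^R(E,\bar R)=V(\mathfrak p)\cap\operatorname{Ass}E.\tag{4}$$

### Step 2. A chain condition

For each mild prime $\mathfrak m\supseteq\mathfrak p$, fix a map $R_{\mathfrak m}\to R'=V[[x]]$ as in (M2). Let $\varpi$ be a uniformizer of $V$, and put
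$$B=B(\mathfrak m)=R'/\varpi R'=k[[x]].$$

By (M1), $\mathfrak pR_{\mathfrak m}=\pi R_{\mathfrak m}$ and $\bar R_{\mathfrak m}$ is regular. Since $\sqrt{pR'}=\varpi R'$, we get a local map $\bar R_{\mathfrak m}\to B$, and
$$\dim B/\mathfrak mB=\dim R'/\mathfrak mR'=\dim R'-\dim R_{\mathfrak m}=\dim B-\dim\bar R_{\mathfrak m}.$$
A local map from a regular local ring to a Cohen–Macaulay local ring is flat when this dimension equality holds [Mat, Theorem 23.1]. So $\bar R_{\mathfrak m}\to B$ is faithfully flat.

Put
$$\bar G=G\otimes_R\bar R=\bigoplus_{g_i\notin\mathfrak p}\bar R_{g_i},\qquad\bar G_0=\bigoplus_{g_i\notin\mathfrak p}\bar R\,g_i^{-1}.$$
The module $\bar G_0$ is Noetherian. Call a submodule $N\subseteq\bar G$ *stable* if, for every mild $\mathfrak m\supseteq\mathfrak p$, the module $N\otimes_{\bar R}B(\mathfrak m)$ is a $D$-submodule of $\bar G\otimes_{\bar R}B(\mathfrak m)$.

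**Lemma 5.1.**

*(a) If $N\subseteq N'$ are stable and $N\cap\bar G_0=N'\cap\bar G_0$, then $N_Q=N'_Q$ for all $Q\in X$.*

*(b) If $N$ is stable, then $X\cap\operatorname{Ass}(\bar G/N)$ is finite.*

*Proof.* (a) We may assume that $\mathfrak p\subseteq Q\subseteq\mathfrak m$ with $\mathfrak m$ mild. Flat base change preserves finite intersections. So Theorem 4.2 gives $N\otimes B(\mathfrak m)=N'\otimes B(\mathfrak m)$. By faithful flatness, $N_{\mathfrak m}=N'_{\mathfrak m}$.

(b) Suppose not, and choose a counterexample $N$ with $N\cap\bar G_0$ maximal. Let $P$ be a maximal element of $X\cap\operatorname{Ass}(\bar G/N)$. Define $N'$ by $N'/N=\Gamma_P(\bar G/N)$.

The submodule $N'$ is stable. Indeed, $\Gamma_P$ commutes with flat base change, and the $J$-power torsion of a $D$-module is a $D$-submodule for every ideal $J$.

By the choice of $P$, we have $X\cap\operatorname{Ass}(N'/N)=\{P\}$. So $X\cap\operatorname{Ass}(\bar G/N')$ is still infinite. Since $N_P\ne N'_P$, part (a) gives $N\cap\bar G_0\subsetneq N'\cap\bar G_0$. This contradicts the choice of $N$. ∎

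### Step 3. Each $X_{\mathfrak p}$ is finite

Put
$$Z=\ker(G\to H),\qquad N=\operatorname{im}(Z\to\bar G),\qquad N'=\ker(\bar G\to H\otimes_R\bar R).$$
Since $G$ and $H$ are flat over $R$,
$$\operatorname{Tor}_1^R(C,\bar R)=N'/N.\tag{5}$$

We claim that $N$ and $N'$ are stable. Fix a mild $\mathfrak m\supseteq\mathfrak p$, with $R'$ and $B$ as in Step 2.

The module $N'\otimes B$ is the kernel of $\gamma\colon G\otimes B\to H\otimes B$. This map is $D$-linear, because $\gamma$ is an integer matrix.

The module $N\otimes B$ is the image in $G\otimes B$ of
$$Z\otimes_RR'=\ker(\gamma\colon G\otimes R'\to H\otimes R').$$
The operators $\partial^{[\alpha]}$ act $V$-linearly on $R'=V[[x]]$ and on its localizations. They commute with $\gamma$, so they preserve this kernel. Modulo $\varpi$ they reduce to the operators $\partial^{[\alpha]}$ of $B$. Hence $N\otimes B$ is a $D$-submodule, which proves the claim.

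By (4) and (5), we have $X_{\mathfrak p}\subseteq X\cap\operatorname{Ass}(\bar G/N)$. This set is finite by Lemma 5.1(b).

### Step 4. Almost all $X_{\mathfrak p}$ are empty

The matrix $\gamma$ maps $G_0=\bigoplus_i Rg_i^{-1}$ into $H_0=(Rf^{-1})^s$. Let $C_0$ be the cokernel of this map. It is finitely generated.

Discard those $\mathfrak p$ that contain $f$ or are contained in an associated prime of $C_0$. There are finitely many of the first kind, because $\mathfrak p$ has height one. There are finitely many of the second kind, because each associated prime of $C_0$ contains at most one prime number.

Let $\mathfrak p$ be any remaining prime. Since $f\notin\mathfrak p$, we have $G_0\otimes\bar R=\bar G_0$, and $H_0\otimes\bar R$ embeds in $H\otimes\bar R$. Hence
$$N'\cap\bar G_0=\ker(G_0\otimes\bar R\to H_0\otimes\bar R).$$
By (4), $\operatorname{Tor}_1^R(C_0,\bar R)=0$. So every element of this kernel lifts to $\ker(G_0\to H_0)\subseteq Z$. Thus $N'\cap\bar G_0=N\cap\bar G_0$.

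By Lemma 5.1(a), $N'/N$ vanishes at every point of $X$. By (4) and (5), $X_{\mathfrak p}$ is empty.

This proves the first assertion of Theorem A. The second follows from Lemma 6.1(b) below, with $e=1$. ∎

## 6. Mild primes and the proof of Corollary B

**Lemma 6.1.** *Let $O$ be a regular local ring of mixed characteristic with $p=u\pi^e$ as in (M1). Then (M2) holds in each of the following cases.*

*(a) $\hat O$ is a power series ring over a complete DVR.*

*(b) $p\nmid e$.*

*(c) There is a local map from a DVR $A$ to $O$ that sends a uniformizer to $\pi$ and induces a separable extension of residue fields.*

*(d) $O$ is a localization of a smooth algebra over a DVR $A$, and $A\to O$ is local.*

*Proof.* We use the following fact [EGA III, Chapter 0, 10.3.1]. Given a Noetherian local ring $(A,\mathfrak n)$ and an extension $k$ of its residue field, there is a flat local map to a complete Noetherian local ring $A'$ with maximal ideal $\mathfrak nA'$ and residue field $k$. If $A$ is regular, then so is $A'$, with the same regular parameters. We call this *extending the residue field to $k$*.

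(a) Write $\hat O=V_0[[x]]$. Obtain $V$ from $V_0$ by extending the residue field to its algebraic closure. The map $V_0[[x]]\to V[[x]]$ is flat by [Mat, Theorem 23.1].

(b) Obtain $O'$ from $O$ by extending the residue field to its algebraic closure $k$. By Hensel's lemma, $u=w^e$ for a unit $w\in O'$. Cohen's theorem gives a coefficient ring $W(k)\to O'$. The DVR $V=W(k)[t]/(t^e-p)$ then maps to $O'$ by $t\mapsto w\pi$.

Complete $w\pi$ to a regular system of parameters of $O'$. This gives a surjection $V[[x]]\to O'$ between regular local rings of the same dimension. It is therefore an isomorphism.

(c) Obtain $V_0$ from $A$ by extending the residue field to that of $O$. By separability, $A\to V_0$ is formally smooth for the adic topologies [Mat, Theorems 26.9 and 28.10]. So there is an $A$-algebra map $V_0\to\hat O$ inducing the identity on residue fields. As in (b), $\hat O\cong V_0[[x]]$. Now apply (a).

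(d) Write $O=S_{\mathfrak n}$ with $S$ smooth over $A$. Let $k$ be an algebraic closure of $\kappa(\mathfrak n)$, and obtain $V$ from $A$ by extending the residue field to $k$. The map $S\otimes_AV\to k$ defines a $k$-rational point on the closed fibre of a smooth $V$-scheme. The completed local ring at this point is $V[[x]]$, and it is a flat local extension of $O$. ∎

*Proof of Corollary B.* By Theorem A, it suffices to show that every prime $\mathfrak m$ is mild. This is immediate if $R_{\mathfrak m}$ contains a field, which settles case (1). Suppose that $R_{\mathfrak m}$ has mixed characteristic.

In case (2), condition (M1) holds with $\pi=p$, and Lemma 6.1(b) applies.

In cases (3) and (4), let $\mathfrak p$ be the preimage of $\mathfrak m$ in $A$, and let $\pi$ be a uniformizer of $A_{\mathfrak p}$. The ring $R_{\mathfrak m}/\pi R_{\mathfrak m}$ is regular, so (M1) holds. Condition (M2) follows from Lemma 6.1(b) or (c) in case (3), and from Lemma 6.1(d) in case (4). ∎
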